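\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}

\title{Undirected Connectivity in Linear Time Needs Polynomial Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Breadth-first search decides undirected $s$--$t$ connectivity in linear time, and a random walk decides it in logarithmic space. We prove that no algorithm does both. The algorithm has random access to the adjacency lists of the graph, may be randomized with two-sided error, and may use its workspace in any way. We show that if it makes at most $kn$ queries on graphs with $n$ vertices and at most $2n$ edges, then it needs $n^{k^{-O(k^2)}}$ bits of workspace. In particular:
\begin{itemize}
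\item Linear time requires space $n^{\Omega(1)}$.
\item Polylogarithmic space requires time $\Omega\big(n\sqrt{\log\log n/\log\log\log n}\big)$.
\end{itemize}
The same bounds hold for deciding whether the whole graph is connected. To our knowledge, superlinear time bounds for these problems were previously known only for restricted machines, such as automata that move pebbles on the graph [Edmonds, SIAM J. Comput. 1998].
\end{abstract}

\section{Introduction}

There are two classical ways to decide whether vertices $s$ and $t$ of an undirected graph with $n$ vertices and $m$ edges are connected. Breadth-first search takes optimal time $O(m+n)$ and uses linear space. The random walk of Aleliunas et al.~\cite{AKLLR79} uses $O(\log n)$ bits and takes time $O(mn)$. Aleliunas et al.\ asked what lies between these two algorithms. Later work gave algorithms whose time improves as their space grows \cite{BKRU94,Fei97,Kos13}, and Reingold~\cite{Rei08} showed that logarithmic space suffices even without randomness.

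It has remained unknown whether any tradeoff is \emph{necessary}. Beame et al.~\cite{BBRRT96,BBRRT99} and Edmonds~\cite{Edm98} proved tradeoffs for automata that move pebbles on the graph. Such an automaton cannot scan the input by address, compute with vertex names, or keep a checksum of the edges it has seen. For algorithms that can do these things, we know of no time bound beyond the $\Omega(m)$ needed to read the input \cite{Kos13}.

Aryanfard, Henzinger, Kuszmaul, Nogler, and Vassilevska Williams~\cite{AHKNV26} recently proved time--space tradeoffs for unrestricted algorithms when the graph changes over time. Their proofs use that the algorithm faces more possible questions than its workspace can hold answers. The static problem asks one question, with a one-bit answer.

\begin{center}
\emph{Can undirected $s$--$t$ connectivity be decided in linear time\\ and logarithmic space simultaneously?}
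\end{center}

We show that it cannot, even if the space is raised to $n^{o(1)}$.

\subsection{The Model}

We use the adjacency-list model of \cite{AHKNV26}, without updates. The input is a simple undirected graph on the vertex set $[n]$, together with $s,t\in[n]$. The neighbors of each vertex are stored in an array, in an arbitrary fixed order. A \emph{query} $(v,j)$ returns the degree of $v$ and, if it exists, the $j$th neighbor of $v$.

An algorithm with \emph{$B$ bits of workspace} retains $B$ bits from one query to the next. Its computation between queries is free and may be nonuniform. It also has free access to $s$, $t$, the number of queries made so far, and an unlimited random string. It is thus a general randomized branching program. A lower bound on its number of queries is also a lower bound on the time of a word RAM with a read-only input.

\subsection{Our Results}

\begin{theorem}[Time--space tradeoff]\label{thm:main}
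There is a constant $c$ such that the following holds for all sufficiently large $n$, all $k\ge2$, and all $B\ge\log n$. Suppose that a randomized algorithm with $B$ bits of workspace makes at most $kn$ queries and decides $s$--$t$ connectivity, with error probability at most $1/3$, on every graph with $n$ vertices and at most $2n$ edges. Then
\[
B\ge n^{k^{-ck^2}}.
\]
The same holds for deciding whether the graph is connected.
\end{theorem}

Solving for $k$ gives the following.

\begin{corollary}
On graphs with $O(n)$ edges, both problems require $\omega(n)$ queries when $B=n^{o(1)}$. They require $\Omega\big(n\sqrt{\log\log n/\log\log\log n}\big)$ queries when $B\le2^{(\log n)^{1-\varepsilon}}$ for a constant $\varepsilon>0$.
\end{corollary}

\paragraph{Scope.}
Our time bound is only slightly superlinear, and it is much smaller than Edmonds' bound for pebble automata. It does not exclude linear time with, say, $\sqrt n$ bits. The hard graphs have vertices of large degree, and the proof uses that it is costly to find a given neighbor in a list. It therefore does not cover bounded degree, sorted lists, or lists with cross pointers. Appendix~\ref{sec:related} discusses earlier work and the origin of the techniques we use.

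\subsection{Technical Overview}

\paragraph{From slow links to the lower bound.}
Consider three parallel tracks that pass through a long sequence of switches, each of which permutes the tracks. The two ends of track $0$ are connected exactly when the product of the permutations fixes $0$. If two players share the switches, and their shares alternate many times along the tracks, they need much communication to decide this. The method of Ajtai~\cite{Ajt02,Ajt05} and Beame et al.~\cite{BSSV03} extracts two such players from any fast algorithm with small space, by giving each player a random set of time intervals.

This alone proves nothing, because an algorithm can follow the tracks. Each time interval then reads one contiguous stretch, and there are few alternations. We therefore interrupt the tracks by \emph{slow links}. These are connected graphs with $\ell$ edges that no small-space algorithm can cross with fewer than $\Lambda\ell$ queries, for a large $\Lambda$. A fast algorithm crosses few links, so it rarely reads two nearby switches in the same time interval. The two players then alternate often, and the algorithm fails.

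\paragraph{Building slow links.}
Take a random $d$-regular graph, and replace each edge by two smaller links, its \emph{arms}. Let $M$ be the number of arms, and hide the exit behind a random one. A walk that never leaves a vertex twice by the same arm finds the exit after $M/2$ steps on average. Each step crosses two arms, so the walk crosses $M$ arms, and the ratio of cost to size is unchanged. Any unavoidable repetition increases this ratio. By nesting the construction, we can make it as large as we like.

A walk without repetitions does exist: at each vertex, leave by the list entry that follows the one you came from. We make this rule slightly too expensive by padding the lists with leaves. An algorithm might also try to locate the exit by a checksum. We prevent this by adding many more false exits than the workspace can record.

\paragraph{Why repetitions are unavoidable.}
The main step is to rule out every other strategy. A strategy that wastes almost nothing must, on reaching a vertex, soon leave it by another arm, having read little of its list. This choice is a function of the arrival arm and of the memory state before the arrival. There are few memory states, so we can show that all of these functions behave as if different arrivals chose independently. Independent choices collide, by the Cauchy--Schwarz inequality. The algorithm may also delay its choice while it explores elsewhere. We deal with this by counting repetitions only at a sparse random set of vertices, which exists only in the analysis.

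\section{Preliminaries}

\paragraph{Programs and runs.}
Fixing the random string of an algorithm gives a deterministic \emph{program}. Its \emph{state} consists of the workspace, $s$, $t$, and the number of queries made. We assume that $B\ge\log n$ is an integer and that the program makes at most $n^2$ queries. It then has at most $2^{6B}$ states. Put
\[
h=\lceil n^{0.9}\rceil,\qquad J=B^2.
\]
A \emph{run} is a sequence of at most $h$ consecutive queries that the program makes on the input when started in \emph{any} state, reachable or not. Every contiguous part of a run is a run.

A \emph{cell} is an entry of an adjacency list. A query \emph{reads} an edge if it asks for one of the two cells of that edge. A run \emph{sees} the vertices that it queries and the vertices that are returned to it. A \emph{root} of a run is a vertex that it queries without having seen it earlier in the run. Every other seen vertex was first returned by a query at some earlier vertex. Following these first sightings backwards from a vertex gives its \emph{trail}, a path of read edges that ends at a root.

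\paragraph{Probability.}
An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $2^{-\Omega(B^2)}$. We freely take union bounds over $2^{O(B)}$ such events, in particular over all start states and lengths of runs. We use Azuma's inequality in the following form. If $Y_1,\dots,Y_L\in[0,a]$ are revealed in order, then every prefix sum is within $\Delta$ of the sum of the conditional expectations, except with probability $2L\exp(-\Delta^2/(2La^2))$.

We always build a graph with ordered lists first, and then name its vertices by a uniformly random bijection with $[n]$.

\begin{lemma}\label{lem:roots}
Fix a graph before naming it. In a run from a fixed state, each new root is uniform among the unseen vertices, given the past. For every set $U$ of at most $n/(4h)$ vertices, w.o.p.\ every run has fewer than $J$ roots in $U$.
\end{lemma}
\begin{proof}
Given the past, the unseen names are assigned uniformly to the unseen vertices, of which there are at least $n/2$. So a run has $J$ roots in $U$ with probability at most $\binom hJ(2|U|/n)^J\le2^{-J}$.
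\end{proof}

\paragraph{Links.}
A \emph{link} is a connected graph with ordered lists and two distinct \emph{terminals}. Each terminal has one extra cell, for an edge that attaches the link to the rest of the input. The \emph{size} of a link is its number of edges. A run \emph{crosses} a link if the edges of the link that it reads contain a path between the terminals. For a given program and input, a link is \emph{$T$-slow} if every run that crosses it makes at least $T$ queries at its vertices.

\begin{theorem}[Slow links]\label{thm:links}
There is a constant $c_1\ge100$ with the following property. Let $n$ be large, and let $\Lambda\ge2$ be an integer with $B^{c_1\Lambda^4}\le n$. Then there is a distribution over links of a common size $\ell\in[B^4,n^{0.01}]$ and a common number of vertices such that the following holds for every program. If an $n$-vertex input is formed by attaching independent links from this distribution to a fixed graph and naming the vertices at random, then w.o.p.\ all these links are $\Lambda\ell$-slow.
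\end{theorem}

We derive Theorem~\ref{thm:main} from Theorem~\ref{thm:links} in Section~\ref{sec:main}, and prove Theorem~\ref{thm:links} in Section~\ref{sec:links}.

\section{Lower Bound from Slow Links}\label{sec:main}

By increasing $c$, we may assume that $k$ is an integer larger than a suitable constant. Put
\[
\kappa=2000k,\quad Q=\kappa^4,\quad L=1000\kappa,\quad \delta=Q^{-(L+1)(2\kappa+1)},\quad W=8/\delta,\quad \Lambda=\kappa/\delta^2 .
\]
Suppose, for a contradiction, that $B<n^{k^{-ck^2}}$. Since $\Lambda=k^{O(k^2)}$, a large enough $c$ gives $B^{c_1\Lambda^4}\le n$. So Theorem~\ref{thm:links} applies, and moreover $\Lambda\le\log n$ and $B\le n^{0.01}$.

\subsection{Construction}

Let $\ell$ be the size of the links, and let $P=\lfloor n/(10\ell)\rfloor\ge n^{0.99}/11$. A \emph{row} has $\ell+1$ layers of three vertices, one on each of the \emph{tracks} $0,1,2$. Consecutive layers are joined by a perfect matching, which we call a \emph{switch} and view as a permutation of $\mathbb Z_3$. The switches are uniform and independent. Each vertex lists its left neighbor before its right one, so a switch affects only six fixed cells.

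We place $P$ rows in sequence. On each track, a link joins the last layer of each row to the first layer of the next row. \emph{Segment} $j$ consists of row $j$ and the links that follow it. Let $s,s',s''$ be the first vertices of the tracks $0,1,2$, and let $t$ be the last vertex of track $0$. We add the edges $ts'$ and $s's''$, and attach a path to $s$ to bring the number of vertices to $n$. The graph has at most $2n$ edges.

Let $u\in\mathbb Z_3$ be the image of $0$ under the composition of all switches. If $u=0$, the graph is connected. Otherwise, $s$ and $t$ lie in different components. Put $\omega=e^{2\pi i/3}$ and $\chi=\omega^u+\omega^{-u}$, so that $\chi=2$ in the first case and $\chi=-1$ in the second. Let $\mathrm{acc}\in\{0,1\}$ indicate the answer ``connected''. An algorithm for either problem with error at most $1/3$ satisfies
\begin{equation}\label{eq:corr}
\E[\mathrm{acc}\cdot\chi]\ge\tfrac13\cdot2\cdot\tfrac23-\tfrac23\cdot\tfrac13=\tfrac29 .
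\end{equation}
We fix a program for which \eqref{eq:corr} holds.

\subsection{Blocks and Readers}

Cut the computation into $r=\lceil kn/h\rceil\le n^{0.11}$ \emph{blocks} of at most $h$ queries. Each block is a run. For the analysis, choose one switch uniformly from each row, independently of the input. We call the switch chosen in row $j$ \emph{variable} $j$, and write $z\in S_3^P$ for the values of the variables.

A block is a \emph{reader} of a variable if it queries one of its six cells. So that every variable has a reader, we add $r$ dummy blocks. The $b$th dummy block reads the variables $j\equiv b\pmod r$ and has no effect on the computation. Variable $j$ is \emph{exposed} if it shares a reader with a variable $j'$ such that $0<|j-j'|\le W$. As $r>W$, the dummy blocks expose nothing.

\begin{lemma}\label{lem:typical}
With probability at least $0.99-o(1)$, the variables have at most $\kappa$ readers on average, and at most $\delta P/2$ of them are exposed.
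\end{lemma}
\begin{proof}
The expected number of queries to the variables is at most $kn/\ell\le11kP$. By Markov's inequality, the first claim fails with probability at most $0.01$.

Let variable $j$ be exposed, with $W+2<j<P-W-1$. Some block queries a vertex of row $j$ and a vertex of another row within distance $W$. Let $I$ be the union of the segments within distance $W+1$ of $j$, and consider the trails of these two vertices. If the trails end at the same root, or if one of them leaves $I$, then the block crosses a link in $I$. Otherwise the block has two roots in $I$. Call a root \emph{close} if it lies within $2W+2$ segments of an earlier root of the same run. Thus $I$ contains a crossed link or a close root.

By Theorem~\ref{thm:links}, w.o.p.\ the blocks cross at most $kn/(\Lambda\ell)\le11kP/\Lambda$ links. By Lemma~\ref{lem:roots}, each root is close with conditional probability $O(hW\ell/n)\le n^{-0.08}$. By a Chernoff bound, w.o.p.\ every run has at most $n^{0.83}$ close roots. So the number of exposed variables is at most
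\[
(2W+3)\big(11kP/\Lambda+rn^{0.83}+2\big)\le\delta P/2.\qedhere
\]
\end{proof}

We now color the blocks, including the dummy ones, independently of everything else. Choose $i\in\{2,\dots,L+1\}$ uniformly and put $q=Q^{-i}$. Each block independently gets color $1$ with probability $q$, color $2$ with probability $q$, and color $0$ otherwise.

For $p\in\{1,2\}$, let $A_p$ be the set of variables all of whose readers have color $p$. Let $A_p^\nu$ be the set of variables with no reader of color $0$ and exactly $\nu$ readers of color $p$. We say that $A_1$ and $A_2$ have \emph{$g$ alternations} if there are $a_1<b_1<\dots<a_g<b_g$ with all $a_l\in A_1$ and all $b_l\in A_2$.

\begin{lemma}\label{lem:color}
Assume the conclusion of Lemma~\ref{lem:typical}. With probability at least $0.99$ over the coloring, there are integers $\nu\le2\kappa+1$ and $a\in[\delta P,P]$ such that
\begin{itemize}
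\item[(a)] $A_1$ and $A_2$ have at least $a/41$ alternations, and
\item[(b)] $|A_p\triangle A_p^\nu|\le\kappa^{-5/2}a$ for $p=1,2$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $n_\nu$ be the number of variables with exactly $\nu$ readers. For $i\ge1$, let $\nu(i)$ be the smallest maximizer of $n_\nu Q^{-i\nu}$. Some $\nu\le2\kappa$ has $n_\nu\ge P/(4\kappa)$. So the maximum is at least $PQ^{-i(2\kappa+1)}$, and $1\le\nu(i)\le2\kappa+1$. As $\nu(i)$ is nonincreasing, we have $\nu(i-1)=\nu(i+1)$ except with probability $4\kappa/L=0.004$.

Fix such an $i$, and put $\nu=\nu(i)$, $a_0=n_\nu q^\nu\ge\delta P$, and $a=\lceil a_0\rceil$. Maximality at $i-1$ and $i+1$ gives
\[
n_{\nu'}q^{\nu'}\le a_0Q^{-|\nu'-\nu|}\qquad\text{for all }\nu'.
\]
Since $\binom{\nu'}{\nu}\le(\nu+1)^{\nu'-\nu}$, it follows that
\[
\E|A_p\triangle A_p^\nu|\le\sum_{\nu'\ne\nu}n_{\nu'}q^{\nu'}+\sum_{\nu'>\nu}n_{\nu'}\binom{\nu'}{\nu}q^{\nu'}=O(a\kappa^{-3}).
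\]
So (b) fails with probability $O(\kappa^{-1/2})$.

For (a), cut $[P]$ into at most $2P/W$ intervals of length at most $W$. In each interval, split the unexposed variables with $\nu$ readers into consecutive groups of size $q^{-\nu}$. At most $n_\nu/2$ variables are exposed, and at most $2Pq^{-\nu}/W\le n_\nu/4$ are left over. So there are at least $a_0/4$ groups.

The variables of a group have disjoint sets of readers. Hence the group meets both $A_1$ and $A_2$ with probability at least $1-2/e>1/4$. Recoloring a block changes the number of such groups by at most the number of variables that the block reads. By the Efron--Stein inequality, this number has variance at most $h\kappa P=o(a_0^2)$. So it is at least $a_0/20$ with probability $1-o(1)$. Taking elements of $A_1$ and $A_2$ from these groups in turn gives (a).
\end{proof}

\subsection{Rectangles}

In this subsection, everything except $z$ is fixed, including the coloring. The \emph{trace} of $z$ consists of the states in which the blocks start, together with the final answer. There are at most $2^{n^{0.2}}$ traces. Let $R(z)$ be the set of all $z'$ that have the same trace and the same sets $A_1,A_2$ as $z$, and that agree with $z$ outside $A_1\cup A_2$. These sets partition $S_3^P$, and $\mathrm{acc}$ is constant on each of them.

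\begin{lemma}\label{lem:rect}
On the coordinates $A_1\cup A_2$, the set $R(z)$ is a product $X_1\times X_2$ with $X_p\subseteq S_3^{A_p}$.
\end{lemma}
\begin{proof}
Let $z',z''\in R(z)$, and let $y$ agree with $z'$ on $A_1$ and with $z''$ elsewhere. Start each block in the state given by the trace. Blocks of colors $0$ and $1$ do not read $A_2$ on $z'$, so they act on $y$ as on $z'$. Likewise, blocks of colors $0$ and $2$ act on $y$ as on $z''$. Hence $y$ has the same trace. The set $A_1$ consists of the variables that blocks of colors $0$ and $2$ do not read, so it is the same for $y$ as for $z''$. Similarly, $A_2$ is the same for $y$ as for $z'$.
\end{proof}

\begin{lemma}\label{lem:dense}
For all but an $o(1)$ fraction of the $z$, the following holds. If integers $\nu\le2\kappa+1$ and $a\in[\delta P,P]$ satisfy Lemma~\ref{lem:color}(b), then $X_1$ and $X_2$ both have density at least $2^{-a/400}$.
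\end{lemma}
\begin{proof}
By symmetry, consider $X_1$. Fix $\nu$, $a$, and a trace. The blocks of colors $0$ and $2$, started in the states of this trace, together form a decision tree on $z$. Its leaves partition $S_3^P$ into subcubes. Fix one subcube. All its points with the given trace have the same $A_1$, namely the set of free coordinates. They also have the same $A_2^\nu$.

Put $\varepsilon=\kappa^{-5/2}$. Among those points that satisfy (b), the number of possible sets $A_2$ is at most
\[
\big(e/(\varepsilon\delta)\big)^{\varepsilon a}\le2^{a/1000},
\]
because $\log(1/\delta)=O(\kappa^2\log\kappa)$. The points with the given trace and a given $A_2$ form exactly the set $X_1$ of their rectangle. So the points that satisfy (b) and whose $X_1$ has density below $2^{-a/400}$ make up at most a $2^{-a/1000}$ fraction of the subcube. Now sum over $\nu$, $a$, and the traces, using $a\ge\delta P\ge n^{0.9}$.
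\end{proof}

\begin{lemma}\label{lem:disc}
If $A_1$ and $A_2$ have $g$ alternations and $X_1,X_2$ have densities $\rho_1,\rho_2$, then the average of $\chi$ over $R(z)$ has absolute value at most $2\cdot2^{-g/2}/(\rho_1\rho_2)$.
\end{lemma}
\begin{proof}
Each switch is a map $y\mapsto\epsilon y+\gamma$ of $\mathbb Z_3$, with $\epsilon=\pm1$. Then $u$ is the sum over all switches of $\gamma$ times the product of the signs of all later switches. Let the variables in $A_1\cup A_2$ be uniform. Fix everything except the shifts $\vec\gamma=(\gamma_{a_l})_l$ and the signs $\vec\epsilon=(\epsilon_{b_l})_l$. Then
\[
u=\langle\vec\gamma,\theta(\vec\epsilon)\rangle+u_0(\vec\epsilon),\qquad\text{where }\theta_l(\vec\epsilon)=\pm\prod_{l'\ge l}\epsilon_{b_{l'}}.
\]
The map $\theta$ is injective, so the $2^g$ functions $\vec\gamma\mapsto\omega^u$ are orthonormal. By the Cauchy--Schwarz inequality,
\[
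\big|\E[1_{X_1}1_{X_2}\omega^u]\big|\le\big\|\E_{\vec\epsilon}\,[1_{X_2}\omega^u]\big\|_2\le2^{-g/2}.
\]
Average over the fixed values and divide by $\rho_1\rho_2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

By Lemmas~\ref{lem:typical}, \ref{lem:color}, and~\ref{lem:dense}, the following holds with probability at least $0.97$. For some $a\ge\delta P$, the rectangle $R(z)$ has $a/41$ alternations, and both its sides have density at least $2^{-a/400}$. By Lemma~\ref{lem:disc}, the average of $\chi$ over such a rectangle is at most $2\cdot2^{a/200-a/82}=o(1)$ in absolute value. As $\mathrm{acc}$ is constant on every rectangle and $|\chi|\le2$, we get $\E[\mathrm{acc}\cdot\chi]\le0.06+o(1)$. This contradicts \eqref{eq:corr}. \qed

\section{Slow Links}\label{sec:links}

In this section, we prove Theorem~\ref{thm:links}. We keep $h$, $J$, and $\Lambda$, and reuse the other letters. Let $d=d_0\Lambda$, where $d_0$ is a sufficiently large multiple of $10^6$, and take $c_1=30000d_0^4$. Then $B^{300d^4}\le n^{0.01}$, and so $d\le\log n\le B$. Put
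\[
x=d^{-3},\quad \beta=B^{-10},\quad C=B^{20},\quad w=B^{40},\quad m=2B^{200},\quad M=\frac mx,\quad N=\frac Md,\quad Z=\beta M .
\]
Note that $x\ge B^{-3}$ and $\beta\le x^3$.

\subsection{Construction}

We build links level by level. Each level has a size $\ell$ and a cost $T$, and we will show that its links are $T$-slow. At level $0$, the link is a path with $\ell=B^4$ edges, and $T=\ell$. This link is $T$-slow because a query reads at most one edge.

Given a level with $T<\Lambda\ell$, put $D=d+\lceil250xT\rceil$. A \emph{maze} has the following parts.
\begin{description}
\item[Arms.] An \emph{arm} is an independent link of the given level. Its first terminal is joined to a vertex called its \emph{hub}. Its second terminal is its \emph{port}.
\item[Stars.] There are $N+Z$ \emph{ordinary stars}. Each consists of a hub with $d$ arms and $D-d$ leaves, and the list of the hub is in uniformly random order. There are also $Z$ \emph{tip stars}. Each consists of a hub, called a \emph{tip}, with $d-1$ arms and one further neighbor, its \emph{plug}.
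\item[Wires.] The ports are paired by edges called \emph{wires}. The $d-1$ ports of each tip star are wired to one ordinary star, called a \emph{decoy}, and different tip stars have different decoys. The other $N$ ordinary stars are \emph{main} stars, and their $M$ ports are \emph{main} ports. The remaining port of each decoy is wired to a main port, by an \emph{entry wire}. The other main ports are wired to each other. The wiring is uniform among all wirings of this form that make the maze connected.
\item[Doors.] Two of the plugs are the left and right \emph{door}, each with one edge to the outside of the maze. The other $Z-2$ plugs are leaves. The plugs are assigned to the tips by a uniformly random bijection.
\end{description}
A link of the next level is a chain of $C$ independent mazes, in which each right door is joined to the next left door. The two remaining doors are its terminals. Its size $\ell'$ satisfies
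\[
\ell'\le C(N+2Z)(d\ell+d+D)\le CM\ell\,(1+2\beta d)\Big(1+\frac3\ell+\frac{250x\Lambda}{d}\Big)\le\Big(1+\frac{x}{1000}\Big)CM\ell .
\]
We define its cost to be $T'=\lceil(1+x/200)CMT\rceil$. The ratio $T/\ell$ then grows by a factor of at least $1+x/300$ per level, so it reaches $\Lambda$ within $d^4$ levels. We stop at that point. Since $\ell'\le B^{230}\ell$, the final size is at most $B^{300d^4}\le n^{0.01}$.

\begin{lemma}\label{lem:conn}
At least half of all wirings of the above form make the maze connected.
\end{lemma}
\begin{proof}
Choose a wiring uniformly. Some main star has more than $d/2$ entry wires with probability at most $N2^d\beta^{d/2}=o(1)$. Otherwise, fix the entry wires. Consider a set of $a$ main stars with $2y$ remaining ports, and let $2y'$ ports remain outside it. No wire joins this set to the other main stars with probability
\[
\binom{y+y'}{y}\Big/\binom{2y+2y'}{2y}\le\binom{y+y'}{y}^{-1}\le\binom Na^{-d/4},
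\]
as $y\ge ad/4$ and $y'\ge(N-a)d/4$. A union bound over all sets with $0<a<N$ gives $o(1)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:links}}

Fix a maze $X$, at any level and anywhere in the input. We analyze it under the following assumption.
\begin{itemize}
\item[(A)] All arms of $X$ are $T$-slow, and every run has fewer than $J$ roots in $X$.
\end{itemize}
A statement holds \emph{w.o.p.\ under} (A) if the probability that (A) holds and the statement fails is $2^{-\Omega(B^2)}$.

A run \emph{spends $y$ units} in $X$ if it makes $2yT$ queries at vertices of $X$. A \emph{window} is a run that spends at most $w$ units in $X$. An \emph{epoch} is a run that spends at most $m$ units in $X$. The proof relies on two lemmas, which we prove in Sections~\ref{sec:window} to~\ref{sec:repeat}.

\begin{lemma}\label{lem:window}
W.o.p.\ under \textup{(A)}, every window sees at most $(1+3x^2)\beta w$ tips of $X$.
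\end{lemma}

\begin{lemma}\label{lem:epoch}
W.o.p.\ under \textup{(A)}, every epoch sees at most $(1-x/100)\beta m$ tips of $X$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:links}]
By Lemma~\ref{lem:roots}, w.o.p.\ every run has fewer than $J$ roots in each link of each level. The input contains fewer than $n^2$ links and mazes. So, by induction over the levels, it suffices to show that a chain of $C$ mazes that satisfy (A) is w.o.p.\ $T'$-slow.

Suppose that a run spends $y$ units in a maze. Cut it into $\lfloor y/m\rfloor$ epochs of $m$ units, and cut the rest into windows. Since $\beta m=xZ$, the two lemmas show that the number of tips it sees in this maze is at most
\begin{equation}\label{eq:tips}
(1-x/100)\beta y+x^2Z.
\end{equation}

We next show that a run that crosses the chain sees about half of all tips. Fix its start state, and condition on everything except the assignment of plugs to tips in the $C$ mazes. Consider the first time that the run reads an edge between a tip and a plug in maze $j$. If it does so from a door, we sample the assignment as follows. We choose the tip of that door, and a uniformly random order of the other $Z-1$ plugs. When the run asks for the plug of a new tip, it gets the first unused plug in this order. When it asks for the tip of a new plug, it gets a uniformly random unused tip.

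Let $U_j$ be the position of the other door in this order. In all other cases, let $U_j$ be an independent uniform element of $[Z-1]$. The $U_j$ are independent and uniform, so w.o.p.\ $\sum_jU_j\ge(1-x^2)CZ/2$.

Call a maze \emph{spoiled} if it contains a root, or if both its doors are first seen from outside it. Between any two mazes of the second kind there is a root, so at most $2J$ mazes are spoiled. A crossing run enters an unspoiled maze $j$ through one door, and first sees the other door from its tip. By then it has seen at least $U_j$ tips of that maze. So it sees at least $(1/2-x^2)CZ$ tips in total. By \eqref{eq:tips}, its number of queries in the chain is at least
\[
2T\,(1+x/100)\,(1/2-2x^2)\,CM\ge(1+x/200)\,CMT.\qedhere
\]
\end{proof}

In the rest of this section, we drop the condition that the wiring of $X$ makes $X$ connected. By Lemma~\ref{lem:conn}, this changes our failure probabilities by a factor of at most $2$.

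\subsection{Windows}\label{sec:window}

A \emph{source} of a run is a vertex of $X$ that is a root or is first seen from outside $X$. Under (A), a run has at most $2J$ sources.

A \emph{probe} is a query that reads a wire of $X$ for the first time in the current window. It \emph{starts} at the queried port and \emph{lands} on the other port, and it \emph{involves} the stars of both. A probe is \emph{followed} if both of the following hold.
\begin{itemize}
\item It lands on a star, other than its own, that no earlier probe of the window involved.
\item Some later probe of the window involves that star, and the first such probe starts there. We call this later probe the \emph{departure}.
\end{itemize}
For a window, let $e$ be the number of probes, $g$ the number of followed probes, and $H$ the number of queries at hubs of $X$. Different followed probes have different departures, so $g\le e$.

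\begin{lemma}\label{lem:count}
W.o.p.\ under \textup{(A)}, every window satisfies $e+g+H/T\le2w+4J$ and sees at most $\beta g+2x^2\beta w$ tips.
\end{lemma}

The first bound gives $e\le3w$ and $g\le w+2J$. So this lemma implies Lemma~\ref{lem:window}.

\begin{proof}
Consider the port at which a probe starts. Its wire has not been read, so its trail either ends in its arm or passes through the whole arm to the hub. Thus this arm is crossed unless it contains a source. If a followed probe lands on a star with no source, then the trail of the departure port passes through the arm on which the probe landed. So that arm is crossed too. All these arms are distinct. Hence $(e+g-4J)T+H\le2wT$.

Call a followed probe a \emph{hit} if it starts at a main star and lands on a decoy. If a tip is seen, and neither its star nor its decoy contains a source, then the entry wire of the decoy was read by a hit. So it suffices to bound the number of hits by $\beta g+x^2\beta w$.

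Fix the start state and condition on everything except the wiring. We reveal wires as they are probed. We also reveal the type of a star (main, decoy, or tip star) just before the first probe that starts there. Suppose that fewer than $3w$ probes have been made, and that a probe is about to start at an ordinary star $S$. Suppose also that only one earlier probe involved $S$, and that it came from a main star and landed on the port $\eta$ of $S$. We claim that $S$ is a decoy with conditional probability at most
\[
\frac{Z}{M-Z-7wd}\le(1+x^2/10)\beta .
\]

Take a wiring that is consistent with the past and in which $S$ is a decoy. Choose a port $\eta'$ that is wired to a main port and belongs to a main star $S'$ not involved so far. There are at least $M-Z-7wd$ choices. Exchange the roles of $S$ and $S'$ in the wiring, using the cyclic shift of port indices that takes $\eta$ to $\eta'$. Then exchange the partners of $\eta$ and $\eta'$. The new wiring is consistent with the past. In it, $S$ is main, and $S'$ is a decoy whose entry wire ends at $\eta'$. The operation can be undone given $S'$, so each new wiring arises at most $Z$ times. This proves the claim.

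The situation of the claim occurs at most $g$ times, and every hit arises in it. Azuma's inequality, with deviation $x^2\beta w/2$ over $3w$ steps, completes the proof.
\end{proof}

\subsection{Epochs That See Many Tips}

We cut an epoch into at most $m/w$ windows, ending a window whenever it has spent $w$ units. The probes of the epoch are the probes of these windows. A probe is \emph{fresh} if its wire was not read earlier in the epoch, and \emph{stale} otherwise. A fresh probe between main ports is \emph{crowded} if it lands on its own star, or on a star that an earlier probe of the epoch involved.

\begin{lemma}\label{lem:fresh}
W.o.p.\ under \textup{(A)}, at most $xm$ wires join a star to itself, and the following holds for every epoch with at most $2m$ probes. If $F$ of its probes are fresh, then it sees at most $\beta\big(F+F^2/(2M)\big)+O(x^2\beta m)$ tips, and it has $O(xdm)$ crowded probes.
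\end{lemma}
\begin{proof}
Condition on everything except the partners of the main ports. For $j=\lceil xm\rceil$, a union bound shows that $j$ wires join a star to itself with probability at most $(2d)^j/j!$.

Now reveal the wires as the epoch reads them. At most $2J$ entry wires are first read from the decoy, since each of these needs a source in the decoy or its tip star. Let $b_i$ be the number of entry wires found by the first $i$ fresh probes that start at main ports. The next such probe finds an entry wire with probability equal to the number of unread entry wires divided by the number of main ports with unread wires. This is
\[
p_i=\frac{Z-b_i-O(J)}{M-2i+b_i-O(J)} .
\]
By Azuma's inequality, w.o.p.\ $|b_i-\sum_{i'<i}p_{i'}|\le x^3\beta m$ for all $i\le2m$. We apply this three times. First, $p_i\le(1+O(x))\beta$, so $b_i=O(xZ)$. Second, this gives $p_i\ge(1-O(x))\beta$, so $b_i\ge\beta i-O(x^2Z)$. Third, this gives
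\[
p_i\le\beta\cdot\frac{1-i/M+O(x^2)}{1-2i/M-O(x^2)}=\beta\big(1+i/M+O(x^2)\big).
\]
Hence the epoch finds at most $\beta(F+F^2/(2M))+O(x^2\beta m)$ entry wires from main ports. Each tip that it sees requires such a wire or a source.

Finally, a fresh probe is crowded with conditional probability $O(md/M)=O(xd)$, and Azuma's inequality applies again.
\end{proof}

Call a main star \emph{simple} if exactly two ends of probes of the epoch lie in it, namely the landing of a followed probe and the start of its departure. Both probes are then fresh. A simple star is \emph{cheap} if its hub receives at most $D/100$ queries in the epoch, and the star contains no source of the window of these two probes. An epoch is \emph{tight} if it satisfies the following.
\begin{itemize}
\item[(T1)] It has at most $3w$ probes per window and at most $1.01m$ in total. At most $0.54xm$ of them are stale.
\item[(T2)] All but $m/d^{3/2}$ probes land on simple stars, and at least $0.98m$ stars are simple and cheap.
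\end{itemize}

\begin{lemma}\label{lem:tight}
Assume \textup{(A)} and the conclusions of Lemmas~\ref{lem:count} and~\ref{lem:fresh}. Then every epoch that sees more than $(1-x/100)\beta m$ tips is tight.
\end{lemma}
\begin{proof}
Let $e,g,H$ now denote the sums over the windows of the epoch. By Lemma~\ref{lem:count}, we have $e+g+H/T\le(2+x^2)m$, and the epoch sees at most $\beta g+2x^2\beta m$ tips. Together with $g\le e$, this gives
\[
g\ge(1-x/90)m,\qquad e\le(1+x/80)m,\qquad H\le xmT/40 .
\]
As $F\le e$, we have $F^2/(2M)\le(1/2+O(x))xm$. So Lemma~\ref{lem:fresh} gives $F\ge(1-0.52x)m$. The number of stale probes is $e-F\le0.54xm$, which proves (T1).

Only $Zd\le xm$ wires have an end outside the main stars. So at least $m-O(xdm)$ followed probes are fresh, join main ports, and are not crowded. They land on distinct stars, and each of these stars contains at least two ends of probes. There are only $2e\le2m+O(xm)$ ends in total. So $m-O(xdm)$ of these stars are simple, and $O(xdm)=O(m/d^2)$ probes land elsewhere.

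At most $100H/D\le m/100$ hubs receive more than $D/100$ queries. The windows have at most $2Jm/w$ sources in total. This proves (T2).
\end{proof}

It remains to show that tight epochs are unlikely. We will see that (T2) forces more stale probes than (T1) allows.

\subsection{Test Stars and Responses}

Fix the start state and the length of an epoch. Put $\alpha=B^{-50}$ and $\mu=\alpha m$. For the analysis, choose $\alpha N$ of the main stars uniformly at random as \emph{test stars}. They have $\alpha M=\mu/x$ \emph{test ports}. An \emph{outer port} is a port outside the test stars that is wired to a test port. An \emph{arrival} is a fresh probe that starts at an outer port.

Condition on everything except the following two objects.
\begin{itemize}
\item The \emph{arrangement}: which of the named test arms belongs to which test hub, and the order of the lists of the test hubs.
\item The \emph{outer matching}: the bijection between the outer ports and the test ports that are wired to outer ports.
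\end{itemize}
Three operations preserve the distribution of the input: exchanging two test arms while each keeps its wire, reordering the list of a test hub, and exchanging the partners of two outer ports. So the arrangement and the outer matching are uniform and independent.

Call a cell \emph{hidden} if it lies in the list of a test hub, points from an arm to a test hub, or belongs to a wire at a test port. All other cells, and all degrees, are fixed by the conditioning.

A \emph{situation} $\sigma$ consists of a state whose next query reads the wire at an outer port from that port, together with two counters. The counters give the numbers of queries, in total and in $X$, that remain in the current window. There are $2^{O(B)}$ situations.

For a situation $\sigma$ and a test port $\eta$, we simulate the program from $\sigma$ as if this wire ended at $\eta$. Let $v$ be the hub of $\eta$. An arm is \emph{known} if it is the arm of $\eta$, or if the simulation has read its cell in the list of $v$. The simulation answers queries to cells that are not hidden, to this one wire, to the list of $v$, and to the cells by which known arms point to $v$. It stops at the first query to any other hidden cell. It also stops when the window ends, or when $v$ would receive more than $D/100$ queries.

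If the simulation stops at a query for the wire at the port $\xi\ne\eta$ of a known arm, made at $\xi$, then the \emph{response} is $\psi_\sigma(\eta)=\xi$. Otherwise there is no response, and we write $\psi_\sigma(\eta)=\bot$. The response depends on the arrangement only through the star of $\eta$, and it does not depend on the outer matching. If an arrival in situation $\sigma$ lands on $\eta$, the epoch agrees with the simulation until the simulation stops.

For situations $\sigma',\sigma$ and a test port $\eta'$, define
\[
\phi_{\sigma'\sigma}(\eta')=\#\big\{\eta\text{ in the star of }\eta':\ \eta\notin\{\eta',\psi_{\sigma'}(\eta')\},\ \ \bot\ne\psi_\sigma(\eta)\in\{\eta',\psi_{\sigma'}(\eta')\}\big\}.
\]
This counts the ways in which a second visit to the star can leave by a wire that the first visit used. Let $\bar\phi_{\sigma'\sigma}$ be its average over the test ports $\eta'$. Let $\bar p_\sigma$ be the fraction of test ports $\eta$ with $\psi_\sigma(\eta)\ne\bot$, and let $p_\sigma$ be the expectation of $\bar p_\sigma$ over the arrangement.

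\begin{lemma}\label{lem:static}
There is a symmetric function $\Gamma(\sigma',\sigma)\in[0,d]$ with the following properties.
\begin{itemize}
\item[(a)] For every sequence of situations $\sigma_i$ with $y=\sum_i(p_{\sigma_i}-0.02)\ge0$, we have $\sum_{i,j}\Gamma(\sigma_i,\sigma_j)\ge y^2$.
\item[(b)] W.o.p.\ over the arrangement, all situations $\sigma',\sigma$ satisfy
\[
\bar p_\sigma\le p_\sigma+0.001\qquad\text{and}\qquad\bar\phi_{\sigma'\sigma}\ge p_\sigma+\Gamma(\sigma',\sigma)-0.03 .
\]
\end{itemize}
\end{lemma}
\begin{proof}
Choose a random arrangement, a random test star, and two distinct random ports $\eta',\eta$ of that star. Then
\[
\E\bar\phi_{\sigma'\sigma}=(d-1)\Pr[\psi_\sigma(\eta)=\eta',\ \psi_{\sigma'}(\eta')\ne\eta]+(d-1)\Pr[\psi_\sigma(\eta)=\psi_{\sigma'}(\eta')\ne\bot].
\]
A simulation reads at most $D/100$ cells of a randomly ordered list of length $D$. So it reads the cell of any given arm with probability at most $0.01$.

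\emph{The first term.} We have $(d-1)\Pr[\psi_\sigma(\eta)=\eta']=p_\sigma$. Simulations from $\eta$ that read the cell of $\eta$'s own arm contribute at most $0.01$ to this. Condition on any other simulation from $\eta$ with response $\eta'$, and then run the simulation from $\eta'$. It can respond $\eta$ only if it reads the cell of $\eta$'s arm. Each new cell that it reads is that cell with probability at most $1/(0.98D)$. So the first term is at least $p_\sigma-0.01-1/98$.

\emph{The second term.} Let $\mathcal L$ consist of the hub and its list, with the arms of $\eta$ and $\eta'$ removed and their two cells left blank. Let $\psi^*_\sigma(\mathcal L,\eta)$ be defined like $\psi_\sigma(\eta)$, except that reading a blank cell gives $\bot$. This value depends only on $\mathcal L$ and $\eta$. If it is not $\bot$, it equals $\psi_\sigma(\eta)$. For each of the $d-2$ ports $\xi$ of $\mathcal L$, put
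\[
\pi_\sigma(\xi)=\Pr[\psi^*_\sigma(\mathcal L,\eta)=\xi\mid\mathcal L],\qquad\text{and let}\qquad \Gamma(\sigma',\sigma)=(d-1)\,\E_{\mathcal L}\sum_\xi\pi_{\sigma'}(\xi)\pi_\sigma(\xi).
\]
Given $\mathcal L$, the arms of $\eta$ and $\eta'$ are a uniform pair of distinct test arms outside $\mathcal L$. So the second term is at least $\Gamma(\sigma',\sigma)-d/(\alpha M-d)$. Moreover, $\E_{\mathcal L}\sum_\xi\pi_\sigma(\xi)\ge p_\sigma-0.02$, so the Cauchy--Schwarz inequality gives (a).

\emph{Concentration.} Both $\bar p_\sigma$ and $\bar\phi_{\sigma'\sigma}$ are averages over the test stars of quantities in $[0,d]$, each determined by one star. Reveal the test stars one at a time. Any two outcomes for the next star can be coupled so that the final arrangements differ in at most $d+1$ stars. The martingale differences are therefore at most $d(d+1)/(\alpha N)$. By Azuma's inequality, w.o.p.\ both quantities are within $0.001$ of their means. This proves (b).
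\end{proof}

\subsection{Proof of Lemma~\ref{lem:epoch}}\label{sec:repeat}

Say that the test stars are \emph{representative} for the epoch if the following hold.
\begin{itemize}
\item[(R1)] At most $0.65x\mu$ stale probes start at test ports.
\item[(R2)] At most $0.001\mu$ test ports are wired to test ports. At most $1000\mu$ test ports lie on wires that the epoch reads.
\item[(R3)] At most $\mu/(1000d)$ arrivals land on stars that are not simple. Each window has at most $3w$ arrivals.
\item[(R4)] There are at most $1.02\mu$ arrivals, and at least $0.97\mu$ of them have a response.
\end{itemize}

\begin{lemma}\label{lem:rep}
Fix an input that satisfies \textup{(A)}, in which at most $xm$ wires join a star to itself, and on which the epoch is tight. Then the test stars are representative with probability at least $0.1$.
\end{lemma}
\begin{proof}
By (T1) and Markov's inequality, (R1) fails with probability at most $0.54/0.65<0.84$. The two counts in (R2) have expectations at most $(\alpha/x+2x)\mu$ and $2.02\mu$. By (T2), the first count in (R3) has expectation at most $\mu/d^{3/2}$. So (R2) or (R3) fails with probability at most $0.02$.

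By Chebyshev's inequality, with probability $1-o(1)$ at most $1.015\mu$ test stars are simple, and at least $0.975\mu$ are simple and cheap. With (R3), this bounds the number of arrivals.

A window sees vertices of at most $7w$ stars, as each of these contains a source or an end of a probe. Consider a simple and cheap test star, and the window of its two probes. That window sees another test star with probability at most $7w\alpha=o(1)$. So, with probability $1-o(1)$, this happens for at most $0.005\mu$ of these stars.

For each remaining star, the landing probe is an arrival. The star has no source, so the window enters its other arms only from the list of the hub, and only after the arrival. Hence the simulation answers every query up to the departure, and it responds with the departure port. This gives (R4).
\end{proof}

\begin{lemma}\label{lem:notrep}
W.o.p.\ over the input and the test stars, the test stars are not representative.
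\end{lemma}
\begin{proof}
Fix an arrangement that satisfies Lemma~\ref{lem:static}(b), and reveal the outer matching as the epoch reads it. Let the arrivals have situations $\sigma_1,\dots,\sigma_\tau$ and land on the ports $\eta_1,\dots,\eta_\tau$. Call a test port \emph{available} if it is wired to an outer port and its wire has not been read. Given the past, $\sigma_j$ is determined and $\eta_j$ is uniform among the available ports.

Call arrival $j$ a \emph{repeat} if its response is a port whose wire has already been read in the epoch, but not in the current window. A repeat leads to a stale probe from a test port before the next arrival. So under (R1) there are at most $0.65x\mu$ repeats. Let $c_j$ be the number of available ports that would make arrival $j$ a repeat. The conditional probability of a repeat is at least $c_jx/\mu$.

We apply Azuma's inequality to the first $2\mu$ arrivals. W.o.p., the prefix sums of each of the following sequences are within $0.001x\mu$ of the sums of their conditional expectations:
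\begin{itemize}
\item the indicators of repeats;
\item the indicators of responses;
\item for every situation $\sigma$, the values $\phi_{\sigma_i\sigma}(\eta_i)$.
\end{itemize}
Assume this, and suppose that (R1)--(R4) hold. We derive a contradiction.

By (R2), all but an $O(x)$ fraction of the test ports are available at every arrival. As $\phi\le d$, each conditional expectation in the last two sequences is within $0.001$ of the average over all test ports. By (R4) and Lemma~\ref{lem:static}(b), we get
\begin{equation}\label{eq:p}
\sum_jp_{\sigma_j}\ge0.96\mu,
\end{equation}
and, for every $j$,
\begin{equation}\label{eq:phi}
\sum_{i<j}\phi_{\sigma_i\sigma_j}(\eta_i)\ge\sum_{i<j}\big(p_{\sigma_j}+\Gamma(\sigma_i,\sigma_j)-0.031\big)-0.001\mu .
\end{equation}

We now compare the left side of \eqref{eq:phi} with $c_j$. Suppose that arrival $i$ lands on a simple star, in an earlier window than arrival $j$. At the time of arrival $j$, exactly two wires of this star have been read, both in that earlier window. If arrival $i$ has a response, these are the wires at $\eta_i$ and $\psi_{\sigma_i}(\eta_i)$. Then every port counted by $\phi_{\sigma_i\sigma_j}(\eta_i)$ is counted by $c_j$, unless it is wired to a test port. If arrival $i$ has no response, the same is true with one more exception, its departure port. Different arrivals of this kind land on different stars, and every other arrival contributes at most $d$ to \eqref{eq:phi}. So (R2)--(R4) give
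\[
c_j\ge\sum_{i<j}\phi_{\sigma_i\sigma_j}(\eta_i)-0.001\mu-0.05\mu-d\Big(\frac{\mu}{1000d}+3w\Big).
\]

Sum this over $j$ and apply \eqref{eq:phi}, using $p_{\sigma_j}\ge p_{\sigma_i}p_{\sigma_j}$ and $\tau\le1.02\mu$. By \eqref{eq:p} and Lemma~\ref{lem:static}(a),
\begin{align*}
\sum_jc_j&\ge\frac12\Big(\sum_jp_{\sigma_j}\Big)^2+\frac12\sum_{i,j}\Gamma(\sigma_i,\sigma_j)-d\tau-\frac{0.031\tau^2}{2}-0.054\mu\tau\\
&\ge\Big(\frac{0.96^2}{2}+\frac{0.93^2}{2}-0.073\Big)\mu^2\ \ge\ 0.82\mu^2 .
\end{align*}
Hence there are at least $0.81x\mu$ repeats, which contradicts (R1).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:epoch}]
Fix the start state and the length of a run. Let $\mathcal E$ be the event that (A) and the conclusions of Lemmas~\ref{lem:count} and~\ref{lem:fresh} hold, and that this run is an epoch that sees more than $(1-x/100)\beta m$ tips. By Lemmas~\ref{lem:tight} and~\ref{lem:rep}, the test stars are representative with probability at least $0.1\Pr[\mathcal E]$. By Lemma~\ref{lem:notrep}, $\Pr[\mathcal E]=2^{-\Omega(B^2)}$. A union bound over the start states and lengths completes the proof.
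\end{proof}

\appendix
\section{Related Work}\label{sec:related}

\paragraph{Algorithms.}
Broder et al.~\cite{BKRU94}, Feige~\cite{Fei97}, and Kosowski~\cite{Kos13} give randomized tradeoffs for undirected $s$--$t$ connectivity. On sparse graphs, their time--space product is $n^2$ up to polylogarithmic factors. Apers et al.~\cite{AJPW23} give a quantum algorithm with near-linear time and logarithmic space.

\paragraph{Pebble automata.}
Cook and Rackoff~\cite{CR80} introduced jumping automata on graphs. Edmonds~\cite{Edm98} showed that a probabilistic jumping automaton for undirected $s$--$t$ connectivity needs space $\Omega(\log^2n/\log\log n)$ or time $n^{1+\Omega(1/\log\log n)}$. This is the closest predecessor of Theorem~\ref{thm:main}. The plan of nesting a gadget that costs a small extra factor at every level comes from his work. Our gadget and its analysis are different, as they must withstand arbitrary computation on vertex names. Much stronger bounds are known for such automata on directed graphs \cite{EPA99}.

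\paragraph{General branching programs.}
Cutting a computation into blocks and taking a union bound over their start states is the method of Borodin and Cook~\cite{BC82}. Superlinear time bounds for decision problems, such as element distinctness and the evaluation of certain quadratic forms, are due to Beame, Jayram, and Saks~\cite{BJS01}, Ajtai~\cite{Ajt02,Ajt05}, and Beame, Saks, Sun, and Vee~\cite{BSSV03}. The random coloring of blocks, the choice of $q$, and Lemmas~\ref{lem:rect} and~\ref{lem:dense} adapt the arguments of the last three papers. What we add is the use of slow links to force alternations.

\paragraph{Switches and group products.}
Tracks with switches are a standard source of hard instances for dynamic connectivity \cite{MSVT94,HF98,PD06}. Aryanfard et al.~\cite{AHKNV26} combine them with a hidden order that is expensive to discover, and this suggested our construction in Section~\ref{sec:main}. Lemma~\ref{lem:disc} is an elementary discrepancy bound for interleaved group products, a topic studied in depth by Gowers and Viola~\cite{GV15}.

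\paragraph{Forgetting.}
Bounding the number of names that a run uses without having seen them is in the spirit of the ex post facto pebbling of Dwork, Naor, and Wee~\cite{DNW05}. Forcing collisions by applying a martingale bound to all memory states at once resembles the choice--memory tradeoff of Alon, Gurel-Gurevich, and Lubetzky~\cite{AGL10}.

\end{document}
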